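\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand\div{\operatorname{div}}
\newcommand\cof{\operatorname{cof}}
\newcommand\diag{\operatorname{diag}}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M^{3\times3}}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Failure of the Euler-Lagrange equations]{On the failure of Euler-Lagrange Equations and of partial regularity for incompressible energy-minimizers}
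\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that absolute minimizers of the three-dimensional incompressible Mooney-Rivlin energy can be discontinuous at every point, and that they need not have, in any ball, a hydrostatic pressure with integrable stress. This is true of all minimizers with a Baire-typical boundary datum in the energy closure of the smooth volume-preserving diffeomorphisms. The Euler-Lagrange equations fail in the same sense for a continuous datum on the sphere which is a smooth embedding apart from two points. If the pressure is treated as a free unknown, unrelated to the variations of the energy, then a typical minimizer solves the weak Euler-Lagrange system with every integrable body force.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^3$ be a bounded Lipschitz domain filled with an incompressible Mooney-Rivlin material. Up to an additive constant, a deformation $w$ stores the energy
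\begin{equation}\label{energy}
E[w]:=\int_\Om L(\na w)\,dx,\qquad L(P):=\frac{\mu_1}{2}|P|^2+\frac{\mu_2}{2}|\cof P|^2,
\end{equation}
where $\mu_1,\mu_2>0$ are arbitrary. As in \cite{CK}, let $K^{1,r}$ consist of the maps $w\in W^{1,r}$ with $\cof\na w\in L^r$, and put
\begin{equation}
\A:=\{w\in K^{1,2}(\Om,\R^3):\ \det\na w=1\ \text{a.e.}\}.
\end{equation}
The trace $g$ of a map in $\A$ will be called a {\it datum}. We write $\A_g$ for the maps in $\A$ with trace $g$, and $m(g)$ for the infimum of $E$ over $\A_g$. Ball \cite{B77} proved that it is attained. By a {\it minimizer} we always mean a map attaining it. Such a map is in particular a local minimizer in the sense of \cite{CK}.

A smooth minimizer $u$ has a hydrostatic pressure $p$, the Lagrange multiplier of the constraint, and solves the Euler-Lagrange system
\begin{equation}\label{el}
\div S=0,\qquad S:=DL(\na u)-p\cof\na u .
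\end{equation}
The weak form of this system requires the stress $S$ to be locally integrable. For a rough minimizer, the multiplier is identified through variations of the reference or of the deformed configuration. In a ball $B\subset\Om$ the corresponding identities are
\begin{align}
\int_B\big[(\na u)^tS-L(\na u)\,Id\big]:\na\zeta\,dx&=0
&&\text{for all }\zeta\in C_0^\infty(B,\R^3),\label{inner}\\
\int_B S:\na\big[\phi(x,u(x))\big]\,dx&=0
&&\text{for all }\phi\in C_0^\infty(B\times\R^3,\R^3).\label{outer}
\end{align}
Both make sense when $S\in L^1(B)$, and for smooth $(u,p)$ each is equivalent to \eqref{el}. We say that $u$ is {\it in equilibrium in $B$} if there is a measurable $p$ such that $S\in L^1(B)$ and at least one of \eqref{inner}, \eqref{outer} holds.

Chaudhuri and Karakhanyan \cite{CK} studied continuous injective minimizers. They obtained an integrable pressure when $|\na u|^2$ and $|\cof\na u|^2$ are locally in $L\log L$. When $u\in K^{1,3}_{\rm loc}$ they derived \eqref{el}, by an argument which also gives \eqref{outer}. For general minimizers in $\A$ they single out three problems left open since \cite{B77}: integrability of the pressure, validity of the Euler-Lagrange equations, and partial regularity. We show that the last two have negative answers. Below, {\it typical} refers to Baire category in the closure $\G$ of the traces of smooth volume-preserving diffeomorphisms, defined in Section 2. Our results are these.

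\begin{enumerate}
\item[({\bf I})] A change of a smooth datum, small in energy, forces all minimizers to concentrate energy in a thin tube near any prescribed chord of $\Om$. (Theorem \ref{conc})
\medskip
\item[({\bf II})] For a typical datum, no minimizer is in equilibrium in any ball, and $|\cof\na u|^2$ is not in $L\log L$ on any ball. (Theorem \ref{main})
\medskip
\item[({\bf III})] The same happens in a given ball for a continuous datum, the trace of a map which is a smooth diffeomorphism outside one segment. (Theorem \ref{tame})
\medskip
\item[({\bf IV})] For a typical datum, every minimizer is bounded, one-to-one almost everywhere, and discontinuous at every point of $\Om$. (Theorem \ref{disc})
\medskip
\item[({\bf V})] For a typical datum, every minimizer and every $f\in L^1$, some integrable function $p$ gives $S\in L^1$ and $\div S=f$. (Theorem \ref{spur})
\end{enumerate}
\medskip

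Result ({\bf V}) shows that $p$ has to be tied to the variational problem, as in our definition of equilibrium. With $p$ left free, the typical minimizer does solve \eqref{el}, but it solves the system with every other load as well. The minimizers in ({\bf II})--({\bf V}) can be taken arbitrarily close to the identity in the energy norm.

The classical positive results assume some regularity in advance. LeTallec and Oden \cite{TO} obtained the pressure for $W^{2,r}$ minimizers with $r$ above the dimension. In the plane, Bauman, Owen and Phillips \cite{BOP} proved such minimizers smooth, and Evans and Gariepy \cite{EG} proved partial regularity of non-degenerate Lipschitz minimizers; see also \cite{Ka}. Without a constraint on the Jacobian, partial regularity holds for large classes of quasiconvex and polyconvex integrals, whatever the boundary values \cite{Ev,FH,GK}. In that setting the known nowhere $C^1$ examples \cite{MS,Sz} are critical points which do not minimize, while the singular minimizer of Guerra and Tione \cite{GT} has one singular point.

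Minimizers violating the Euler-Lagrange equation were found in one dimension by Ball and Mizel \cite{BM}; the question for elasticity is discussed in \cite{B02}. \v Sver\'ak \cite{Sv} observed that {\it deformations} in $K^{1,2}$ may be totally discontinuous, and finite energy deformations collapsing a segment go back to \cite{B81}. Recently Barchiesi, Henao, Mora-Corral and Rodiac \cite{BHMR} used boundary values to force a singularity, and a Lavrentiev gap, for a compressible neo-Hookean energy. Their singularity is the dipole of Conti and De Lellis \cite{CD}, and their result requires the energy to grow slowly as the Jacobian tends to zero.

The idea behind ({\bf I}) is to push two thin needles into the body until their flat tips almost meet. The needles cost little, because a line has zero capacity. Across the narrow gap between the tips, the inverse of {\it every} admissible map has to travel from one end of the chord to the other. This gives a lower bound for the energy. We match it by composing an arbitrary, possibly discontinuous, minimizer with an explicit diffeomorphism placed at a generic position. The two bounds determine the new minimizers in the gap, and the singular integral representation of the pressure, an idea taken from \cite{CK}, then determines their stress. Averaging over positions is a device of Federer and Fleming \cite{FF}. Inserting singularities by small changes of the boundary values is familiar for harmonic maps \cite{AL}.

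Our final data are limits of smooth embeddings, but they are not embeddings. We do not decide whether a minimizer with a fixed smooth injective datum is partially regular or in equilibrium; see, however, Remark \ref{noeps}. Nor do we decide whether the pressure itself, as opposed to the stress, can fail to be integrable.

Section 2 contains preliminaries. We prove ({\bf I}) in Section 3, ({\bf II}) and ({\bf III}) in Section 4, ({\bf IV}) in Section 5, and ({\bf V}) in Section 6. We write $F=\na u$ and $H=\cof\na u$, and likewise $F_j,H_j$ and $\tilde F,\tilde H$ for maps $u_j$ and $\tilde u$. Divergences of matrices are taken row by row, and $2B$ is the concentric double of a ball $B$.

\section{Boundary data and the hydrostatic pressure}

We give $\A$ the {\it strong topology}: $u_j\to u$ in $W^{1,2}$ and $H_j\to H$ in $L^2$. We recall the compactness theorem of \cite{B77}.

\begin{theorem}[\bf Ball]\label{ball}
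Let $u_j\in\A$ have bounded energies, and traces bounded in $L^2(\pa\Om)$. Then there is $u\in\A$ such that, along a subsequence, $u_j\rightharpoonup u$ in $W^{1,2}$ and $H_j\rightharpoonup H$ in $L^2$.
\end{theorem}

In this situation the traces converge in $L^2(\pa\Om)$ and $E[u]\le\liminf E[u_j]$. If $E[u_j]\to E[u]$, the convergence is strong. In particular $m$, extended by $+\infty$, is lower semicontinuous on $L^2(\pa\Om,\R^3)$.

Fix an open ball $O\supset\overline\Om$. Let $\D$ be the group of smooth volume-preserving diffeomorphisms of $\R^3$ which equal the identity outside a compact subset of $O$. We use the same letter for an element of $\D$ and for its trace. On the set of data consider the metric
$$
d(g,g'):=\|g-g'\|_{L^2(\pa\Om)}+|m(g)-m(g')|,
$$
and let $\G$ be the closure of the traces of $\D$. A property holds for a {\it typical} datum if it holds on a countable intersection of dense open subsets of $\G$. When $g\in\D$, maps in $\A_g$ are extended by $g$ to $\R^3$, and $E_O$ denotes the energy on $O$.

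The next lemma is known, see \cite{Sv,MQY}. We include the short proof.

\begin{lemma}\label{inv}
{\rm(a)} For $w\in K^{1,2}(\Om,\R^3)$ and $\psi\in C_0^\infty(\R^3)$, the integral $\int_\Om\psi(w)\det\na w$ depends only on $\psi$ and the trace of $w$.

{\rm(b)} If $g\in\D$ and $u\in\A_g$, then, up to null sets, $u$ is a measure-preserving bijection of $\R^3$. Its inverse $v$ is in $W^{1,2}_{\rm loc}$, satisfies $\na v=H^t\circ v$, and equals $g^{-1}$ outside $g(\overline\Om)$.

{\rm(c)} If $g\in\G$, every $u\in\A_g$ is one-to-one almost everywhere, with values in $\overline O$.
\end{lemma}

\noindent{\bf Proof.} (a) Let $w,w'\in K^{1,2}$ have the same trace. Their cofactors are divergence free and in $L^2$, hence orthogonal to gradients of $W^{1,2}_0$ maps. Moreover $\cof\na w-\cof\na w'$ is orthogonal to $\na\chi$ for all $\chi\in C^\infty(\overline\Om,\R^3)$. This is clear if $w,w'$ are smooth and agree near $\pa\Om$, and follows in general by approximation in $W^{1,2}$. By density it holds for $\chi\in W^{1,2}$. Write $\psi=\div\phi$ with $\phi$ smooth, bounded and Lipschitz. Then
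$$
\int_\Om\cof\na w:\na(\phi\circ w)=\int_\Om\cof\na w:\na(\phi\circ w')=\int_\Om\cof\na w':\na(\phi\circ w'),
$$
which is the assertion.

(b) By (a), $u$ preserves Lebesgue measure on $\R^3$. The area formula for approximately differentiable maps then shows that $u$ is one-to-one outside a null set. Testing $\div H=0$ with $x_k\,\phi(u)$, where $\phi\in C_0^\infty(\R^3,\R^3)$, and changing variables gives $\int v^k\div\phi=-\int\phi\cdot(He_k)\circ v$.

(c) By (b) and Theorem \ref{ball}, some $u\in\A_g$ satisfies $\int_\Om\psi(u)\le\int_O\psi$ for all $0\le\psi\in C_0^\infty$. By (a) all of them do, and the area formula applies again. \qed
\medskip

Call an open set $\mathcal O\subset\A$ {\it attainable} if for all $g\in\D$ and $\delta>0$ there is $g'\in\D$, with $d(g,g')<\delta$, all of whose minimizers lie in $\mathcal O$.

\begin{lemma}\label{baire}
{\rm(a)} $\G$ is completely metrizable.

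{\rm(b)} Suppose that all minimizers with datum $g$ lie in an open set $\mathcal O\subset\A$. Then there is $\delta>0$ such that the same holds for every datum $g'$ with
\begin{equation}\label{near}
\|g'-g\|_{L^2(\pa\Om)}\le\delta,\qquad m(g')\le m(g)+\delta .
\end{equation}

{\rm(c)} Given countably many attainable sets, all minimizers with a typical datum lie in their intersection.
\end{lemma}

\noindent{\bf Proof.} The space of data is isometric to the graph of $m$ in $L^2(\pa\Om)\times\R$. This graph is the intersection of the closed set $\{(g,t):m(g)\le t\}$ with the open sets $\{m(g)>t-1/k\}$, so it is a $G_\delta$ set. This gives (a). If (b) fails, there are minimizers $u_j\notin\mathcal O$ whose traces tend to $g$ and with $\limsup E[u_j]\le m(g)$. By Theorem \ref{ball} a subsequence converges strongly to a minimizer with datum $g$, a contradiction. By (b), each attainable set contains all minimizers for a dense open set of data in $\G$, which proves (c). \qed
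\medskip

We turn to the pressure. For $u\in\A$ put
$$
\Sigma:=\mu_1F^tF-\mu_2H^tH,\qquad \tau:=\mu_1FF^t-\mu_2HH^t .
$$
Differentiating $|\cof P|^2=(\det P)^2|P^{-1}|^2$, we find
\begin{equation}\label{alg}
F^tS=\Sigma+(\mu_2|H|^2-p)\,Id,\qquad SF^t=\tau+(\mu_2|H|^2-p)\,Id .
\end{equation}
Also $|DL(F)|\le C|F|(1+|H|)\in L^1(\Om)$ and $|H|\ge1$. Thus $S\in L^1(B)$ if and only if $pH\in L^1(B)$, and in that case $p\in L^1(B)$.

For $f\in L^1(\Om,\M)$, extended by zero, let $\Pi f$ be the almost everywhere defined singular integral $\sum_{i,k}\pa_i\pa_k\Delta^{-1}f^i_k$. By the Calder\'on-Zygmund theorem \cite[Chapter II]{St},
\begin{equation}\label{cz}
\|\Pi f\|_{L^2}\le C\|f\|_{L^2},\qquad |\{|\Pi f|>t\}|\le Ct^{-1}\|f\|_{L^1}.
\end{equation}

\begin{lemma}\label{rep}
Let $2B\subset\subset\Om$, $f\in L^1(\Om,\M)$, $q\in L^1(2B)$, and $\na q=\div f$ in $2B$. Then
$$
\|q-\Pi f\|_{L^\infty(B)}\le C_B\big(\|f\|_{L^1(\Om)}+\|q\|_{L^1(2B)}\big).
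$$
\end{lemma}

\noindent{\bf Proof.} Let $\Gamma$ be the Newtonian kernel, $\Delta\Gamma=\delta_0$. The distribution $h:=q-\sum\pa_i\pa_k(\Gamma*f^i_k)$ is harmonic in $2B$. Let $\rho_t$ be a radial mollifier whose radius $t$ is less than that of $B$. On $B$ we have
$$
h=\rho_t*q-\sum(\Gamma*\pa_i\pa_k\rho_t)*f^i_k=\rho_t*q-\Pi(\rho_t*f).
$$
The first expression, with $t$ fixed, bounds $h$. By \eqref{cz}, the second tends to $q-\Pi f$ in measure as $t\to0$. \qed
\medskip

Define
$$
p_u:=\Pi\Sigma+\frac{\mu_2}{2}|H|^2-\frac{\mu_1}{2}|F|^2 .
$$
For each ball $B$ with $2B\subset\subset\Om$ fix $\eta\in C_0^\infty(2B)$ with $0\le\eta\le1$ and $\eta=1$ on $B$. Set
\begin{gather*}
J_1^B(u):=\int_B|H|^2\log(2+|H|^2),\qquad J_2^B(u):=\int_B|p_u|\,|H|,\\
J_3^B(u):=\sup\Big\{\int_\Om\eta\,\tau:(\na\xi)(u)\ :\ \xi\in C_0^\infty(\R^3,\R^3),\ \div\xi=0,\ |\xi|\le1\Big\}.
\end{gather*}
These functionals are lower semicontinuous on $\A$. For the first two this follows from Fatou's lemma and \eqref{cz}. The third is a supremum of continuous functionals.

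\begin{lemma}\label{crit}
If $u\in\A$ is in equilibrium in $B_0$ and $2B\subset\subset B_0$, then $J_2^B(u)<\infty$ or $J_3^B(u)<\infty$.
\end{lemma}

\noindent{\bf Proof.} Suppose \eqref{inner} holds. By \eqref{alg}, the integrable function $q:=p-\frac{\mu_2}2|H|^2+\frac{\mu_1}2|F|^2$ solves $\na q=\div\Sigma$. So $p-p_u$ is bounded in $B$ by Lemma \ref{rep}, and $J_2^B(u)<\infty$. If \eqref{outer} holds, take $\phi(x,y)=\eta(x)\xi(y)$ with $\div\xi=0$. Then \eqref{alg} gives $\int\eta\,\tau:(\na\xi)(u)=-\int\xi(u)\cdot S\na\eta$, whence $J_3^B(u)\le\|S\na\eta\|_{L^1}$. \qed

\section{Concentration of energy along a chord}

A {\it chord} is a segment $\sigma(z)=x_0+ze$, $0\le z\le1$, $e\neq0$, contained in $O$ and with both endpoints outside $\overline\Om$. For $c\in W^{1,2}((0,1),\R^3)$ we put
$$
[c]:=|c(0)-x_0|+\|\dot c-e\|_{L^2(0,1)},
$$
so that $|c-\sigma|\le[c]$ on $[0,1]$. The letter $\theta$ always denotes a number in $(0,1)$ smaller than the distance from the endpoints of $\sigma$ to $\overline\Om$.

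Let $g\in\D$ and $u\in\A_g$, with inverse $v$, and let $\gamma:[0,1]\to\R^3$ be smooth. For a.e. $b\in\R^3$ the curve $c_b:=v(\gamma+b)$ is in $W^{1,2}$ and $\dot c_b=\na v(\gamma+b)\dot\gamma$. At each fixed $z$, its continuous representative takes the value $v(\gamma(z)+b)$ for a.e. $b$. These facts follow from smooth approximation of $v$ and Fubini's theorem. Given an open set $U\subset O$, we call $\gamma$ a {\it $\theta$-arc for $(u,\sigma)$ in $U$} if it is an embedding and
\begin{equation}\label{arc}
\gamma+b\subset U,\qquad [c_b]<\theta
\end{equation}
for all $b$ in a set of positive measure. For almost all such $b$, both endpoints of $\gamma+b$ lie outside $g(\overline\Om)$.

\begin{theorem}\label{conc}
Let $u$ be a minimizer with datum $g\in\D$. Let $\gamma$ be a $\theta$-arc for $(u,\sigma)$ in $U$, let $\nu:=\dot\gamma(0)/|\dot\gamma(0)|$, and let $\e>0$. There exist $\Phi_j\in\D$ supported in $U$, numbers $\La_j\to\infty$, and compact sets $Q_j\subset U$ of volume $\e\La_j^{-2}$ shrinking to a point $y_*$ with $|g^{-1}(y_*)-x_0|<\theta$, with the following properties. The data $g_j:=\Phi_j\circ g$ satisfy
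\begin{equation}\label{dist}
\limsup_{j\to\infty}d(g_j,g)\le\frac{\mu_2}{2}(|e|+1)^2\e .
\end{equation}
Let $u_j$ be any minimizers with data $g_j$, for infinitely many $j$, and put
$$
T_j:=u_j^{-1}(Q_j),\qquad G_j:=\La_j\,\mathbf 1_{T_j}\,\nu\otimes e .
$$
Then, along a subsequence, $u_j\rightharpoonup\tilde u\in\A_g$ and:

{\rm(a)} There are a disc $D_j\subset\R^2$ and an almost everywhere bijection $(a,z)\mapsto c_{j,a}(z)$ of $D_j\times[0,1]$ onto $T_j$ which preserves normalized Lebesgue measure. Almost every $c_{j,a}$ is a $W^{1,2}$ curve with both endpoints outside $\overline\Om$, and
$$
\frac1{|D_j|}\int_{D_j}[c_{j,a}]^2\,da<\theta^2 .
$$

{\rm(b)} $\displaystyle\frac1{|T_j|}\int_{T_j}|\La_j^{-1}H_j-\nu\otimes e|^2\,dx<\theta^2$.

{\rm(c)} $\displaystyle\int_O\Big(\frac{\mu_1}{\mu_2}|F_j-\tilde F|^2+|H_j-\tilde H-G_j|^2\Big)dx<\e\theta^2$.
\end{theorem}

We establish two lemmas first. One shows that $\theta$-arcs always exist, although $u$ may be discontinuous. The other provides the model for $\Phi_j$.

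\begin{lemma}\label{arcs}
Let $g\in\D$ and $u\in\A_g$. For every chord $\sigma$, every $\theta$ and every unit vector $\nu$ there is a $\theta$-arc for $(u,\sigma)$ in $O$ with initial direction $\nu$.
\end{lemma}

\noindent{\bf Proof.} {\bf Step 1: An arc of almost minimal length.} Let $0<\delta<|e|/2$ be small. The field $X:=(Fe)\circ v$ is in $L^2_{\rm loc}$, equals $e$ outside $O$, and satisfies $\na v\,X=e$. It is divergence free, because $\int X\cdot\na\psi=\int e\cdot\na(\psi\circ u)=0$ for $\psi\in C_0^\infty$. Let $X_r$ be its mollification at scale $r$, and let $\varphi_t$ be the volume-preserving flow of $X_r$. Then
$$
\int_{\R^3}\int_0^1\big|\na v(\varphi_t(y)+b)X_r(\varphi_t(y))-e\big|\,dt\,dy=\big\|\na v\,\big(X_r(\cdot-b)-X\big)\big\|_{L^1},
$$
which tends to zero as $r\to0$, uniformly for $|b|<r$. The set of $y$ with $|v(y+b)-x_0|<\delta$ has the volume of a ball of radius $\delta$. So for small $r$ and each $|b|<r$, the inner integral is less than $\delta$ on a part of this set of positive measure. By Fubini's theorem there is an orbit $\gamma(t)=\varphi_t(y)$ such that
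\begin{equation}\label{l1}
|c_b(0)-x_0|<\delta,\qquad\int_0^1|\dot c_b-e|\,dt<\delta
\end{equation}
for all $b$ in a set $Y$ of positive measure.

If $\gamma$ were not an embedding of $[0,1]$, the orbit would be stationary or periodic, and would have a period $T\in[1/2,1]$. Then $c_b(T)=c_b(0)$, contrary to \eqref{l1}. For small $\delta$ the curves $c_b$ lie in a closed ball in $O$ outside of which $u$ is the identity. Hence $\gamma+b$ lies in this ball for a.e. $b\in Y$.

\step{Step 2: Reparametrization.} For $b\in Y$, the probability density $w$ proportional to $|\dot c_b|+\delta$ is bounded below and satisfies $\int_0^1|\dot c_b|^2/w\le(|e|+2\delta)^2$. By approximation,
$$
\int_0^1\frac{|\dot c_b|^2}{w}\,dt<(|e|+3\delta)^2
$$
for some polynomial $w$ with rational coefficients, positive on $[0,1]$ and of integral one. There are countably many such polynomials, so after shrinking $Y$ one of them serves for all $b\in Y$. In the parameter $z=\int_0^tw$ we get
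$$
\int_0^1|\dot c_b-e|^2dz\le(|e|+3\delta)^2-2e\cdot(c_b(1)-c_b(0))+|e|^2\le8|e|\delta+9\delta^2 .
$$
Thus $[c_b]<\theta/2$ if $\delta$ is small.

\step{Step 3: The initial direction.} We may assume that $Y$ is compact, that $\gamma+Y\subset O$, and that $\gamma(0)+Y$ misses $g(\overline\Om)$. Let $\Theta$ be a diffeomorphism which is the identity outside the unit ball, and near $0$ is a rotation taking the direction of $\dot\gamma(0)$ to $\nu$. Replace $\gamma$ by $\gamma(0)+t\,\Theta((\gamma-\gamma(0))/t)$. For small $t$ this alters $\gamma$ only on an interval $[0,Ct]$, with uniformly bounded speed. Since $v=g^{-1}$ is smooth near $\gamma(0)+Y$, the numbers $[c_b]$ change by $O(\sqrt t)$. \qed

\begin{lemma}\label{model}
Let $\e>0$ and let $I$ be a compact interval containing $[0,1]$ in its interior. Write $x=(x',x_3)$ and put
$$
K_\la:=\{\pi|x'|^2\le\e\la^2\}\times[0,1],\qquad V_\la:=\{|x'|\le2\la^{1/4}\}\times I .
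$$
For small $\la>0$ there is a smooth volume-preserving diffeomorphism $\Psi_\la$ of $\R^3$, equal to the identity outside $V_\la$, such that $\Psi_\la(x)=(\la^{-1/2}x',\la x_3)$ on $K_\la$ and
\begin{equation}\label{small}
\int_{V_\la}|\na\Psi_\la|^2+\int_{V_\la\setminus K_\la}|(\na\Psi_\la)^{-1}|^2\to0\qquad\text{as }\la\to0 .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Constants in this proof are independent of $\la$.

\step{Step 1: A radial profile.} Put $s_0:=\e\la/2\pi$, $s_1:=\sqrt\la$ and $\ell:=\log(s_1/s_0)$. Define $\omega:=\la$ on $[0,s_0]$,
$$
\omega(s):=\la+(1-\la)\,\ell^{-2}\log^2(s/s_0)\quad\text{on }[s_0,s_1],
$$
and $\omega:=1$ on $[2s_1,\infty)$. On $[s_1,2s_1]$ let $\omega-1$ be the symmetric tent function for which $\int_0^{2s_1}(1-\omega)=0$. Since $\int_0^{s_1}(1-\omega)\le s_0+2s_1/\ell$, its height is $O(1/\ell)$. We have
\begin{equation}\label{omega}
\int_0^{2s_1}\frac{s\,\omega'^2}{\omega}\,ds\le\frac C\ell\to0,\qquad
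\int_{s_0}^{2s_1}\frac{ds}{\omega}\le C\frac{s_0\ell}{\sqrt\la}+Cs_1\ell^2\to0 .
\end{equation}
For the second bound use $\omega\ge\la+(s-s_0)^2/(8s_0^2\ell^2)$ on $[s_0,2s_0]$, and $\omega\ge c/\ell^2$ beyond. Approximating in $W^{1,2}(s_0,2s_1)$, we make $\omega$ smooth. In doing so we keep its positivity, its values outside this interval, its integral, the bound $\omega\le1+C/\ell$, and \eqref{omega}. Let $\bar\omega(s):=s^{-1}\int_0^s\omega$.

\step{Step 2: The map.} Fix $k\in C_0^\infty(\R)$, supported in $I$, with $k(z)=z$ on $[0,1]$ and $k'<1$ elsewhere. Then $n:=1-k'$ is nonnegative with bounded second derivative, so $n'^2\le Cn$. For $(y',z)\in\R^2\times\R$ and $s=|y'|^2/2$, put
$$
\beta:=\omega+(1-\omega)n,\qquad\kappa:=\bar\omega+(1-\bar\omega)n .
$$
These functions are bounded, and $\pa_s(s\kappa)=\beta$. Treating the cases $\omega\le1/2$ and $\omega>1/2$ separately, we see that $\beta\ge c(\omega+n)$ for small $\la$. Likewise $\kappa\ge c(\bar\omega+n)$. Hence
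$$
P_1(y',z):=(\sqrt\kappa\,y',z),\qquad P_2(y',z):=\big(y',\,z-(1-\omega(s))k(z)\big)
$$
are smooth diffeomorphisms, equal to the identity outside $V_\la$, with the same Jacobian $\beta$. Set $\Psi_\la:=P_2\circ P_1^{-1}$. On $\{s\le s_0,\ 0\le z\le1\}=P_1^{-1}(K_\la)$ we have $\kappa=\omega=\la$, so $\Psi_\la$ has the stated form on $K_\la$.

\step{Step 3: The energy.} Put $a_1:=|y'|\,\pa_z\sqrt\kappa$ and $a_2:=|y'|\,\omega'k$. Then $|a_1|\le C$, because $n'^2\le C\kappa$, and $a_2^2\le Cs\omega'^2$. At the point $P_1(y',z)$, the gradient of $\Psi_\la$ multiplies the angular direction by $\kappa^{-1/2}$. On the radial and vertical directions it acts by
$$
\begin{pmatrix}1&0\\a_2&\beta\end{pmatrix}
\begin{pmatrix}\beta/\sqrt\kappa&a_1\\0&1\end{pmatrix}^{-1}
=\begin{pmatrix}\sqrt\kappa/\beta&-a_1\sqrt\kappa/\beta\\ a_2\sqrt\kappa/\beta&\ \beta-a_1a_2\sqrt\kappa/\beta\end{pmatrix},
$$
a matrix of determinant $\sqrt\kappa$. Therefore
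$$
|\na\Psi_\la|^2+|(\na\Psi_\la)^{-1}|^2\le C\Big(\frac{1+s\omega'^2}{\beta^2}+\frac1\kappa\Big).
$$
The volume element is $2\pi\beta\,ds\,dz$. So the integral of the left side over $V_\la\setminus K_\la$ is at most
$$
C\iint\Big(\frac1\beta+\frac{s\omega'^2}{\beta}+\frac\beta\kappa\Big)ds\,dz,
$$
taken over $([0,2s_1]\times I)\setminus([0,s_0]\times[0,1])$. The second term tends to zero by \eqref{omega}, and so does the part of the first term with $s>s_0$. The rest of the first term is at most $C\int_{I\setminus[0,1]}\la/(\la+n)\,dz$, which tends to zero because $n>0$ there. Finally, $\beta/\kappa=1$ for $s\le s_0$, and $\beta/\kappa=s\,\pa_s\log(s\kappa)$ in general. Thus
$$
\int_0^{2s_1}\frac\beta\kappa\,ds\le s_0+2s_1\log\frac{2s_1}{\la s_0}\to0 .
$$
Since $\int_{K_\la}|\na\Psi_\la|^2\le3\e\la$, we obtain \eqref{small}. \qed
\bigskip

\noindent{\bf Proof of Theorem \ref{conc}.} Let $Y$ be a compact set of positive measure on which \eqref{arc} holds.

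\step{Step 1: Transplanting the model.} Extend $\gamma$ slightly beyond $[0,1]$. Choose a smooth positively oriented orthogonal frame $n_1,n_2,\dot\gamma$ with $|n_i|=|\dot\gamma|^{-1/2}$. The map $\Xi_1(a,z):=\gamma(z)+a_1n_1(z)+a_2n_2(z)$ is a diffeomorphism near $\{0\}\times[0,1]$, with Jacobian one on the axis. Compose it on the right with the inverse of
$$
(a,z)\mapsto\Big(\int_0^{a_1}\det\na\Xi_1(t,a_2,z)\,dt,\ a_2,\ z\Big).
$$
The result is a volume-preserving chart $\Xi$ which agrees with $\Xi_1$ to first order on the axis.

Apply Lemma \ref{model} with $\e|\dot\gamma(0)|^2$ in place of $\e$. Take $I$ so close to $[0,1]$ that $\Xi(V_\la)+Y\subset U$ for small $\la$. Let $\Phi_\la:=\Xi\circ\Psi_\la\circ\Xi^{-1}$, extended by the identity, and let $\La:=(\la|\dot\gamma(0)|)^{-1}$. Then $|K_\la|=\e\La^{-2}$ and, uniformly for $x\in K_\la$,
\begin{align*}
(\na\Phi_\la)^{-1}(\Xi(x))&=\na\Xi(x)\,\diag(\la^{1/2},\la^{1/2},\la^{-1})\,\na\Xi(\Psi_\la(x))^{-1}\\
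&=\La\big(\dot\gamma(x_3)\otimes\nu+o(1)\big).
\end{align*}
Put $A_\la:=\na\Phi_\la^t\na\Phi_\la-Id$ and $A'_\la:=(\na\Phi_\la)^{-1}(\na\Phi_\la)^{-t}-Id$. By \eqref{small}, $A_\la\to0$ in $L^1$, while $A'_\la$ is bounded in $L^1$ and converges weakly, as a measure, to $\e\int_0^1\dot\gamma\otimes\dot\gamma\;\delta_{\gamma(z)}\,dz$.

\step{Step 2: Upper bound.} For $b\in Y$ let $\Phi^b_\la:=\Phi_\la(\cdot-b)+b\in\D$. By Lemma \ref{inv},
\begin{equation}\label{conv}
\begin{aligned}
E_O[\Phi^b_\la\circ u]-E_O[u]={}&\frac{\mu_1}2\int_OA_\la(y-b):(FF^t)(v(y))\,dy\\
&+\frac{\mu_2}2\int_OA'_\la(y-b):(\na v^t\na v)(y)\,dy .
\end{aligned}
\end{equation}
As functions of $b$, these integrals are convolutions of fixed $L^1$ functions with bounded, weakly convergent measures of uniformly bounded support. Such convolutions converge in $L^1$: this is clear for continuous functions of compact support, and follows in general by density. So there are a sequence $\la_j\to0$ and a set of full measure in $Y$ on which they converge pointwise. We fix a generic $b$ in this set and write $\Phi_j:=\Phi^b_{\la_j}$ and $c:=c_b$. Then
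\begin{equation}\label{upper}
E_O[\Phi_j\circ u]\to E_O[u]+\frac{\mu_2}{2}\,\e\int_0^1|\dot c|^2,
\end{equation}
and the endpoints of $\gamma+b$ are the points $g(c(0)),g(c(1))\notin g(\overline\Om)$. Formula \eqref{conv} with $g$ in place of $u$ also gives
\begin{equation}\label{datum}
\limsup_{j\to\infty} E_O[g_j]\le E_O[g]+C(g,\gamma)\,\e .
\end{equation}

By \eqref{small}, $g_j\to g$ in $W^{1,2}(O)$. Hence the traces converge and $\liminf m(g_j)\ge m(g)$. The map $\Phi_j\circ u\in\A_{g_j}$ equals $u$ outside a set of vanishing measure, so its energy on $O\setminus\Om$ is at least that of $u$, up to $o(1)$. Now \eqref{dist} follows from \eqref{upper}.

Let $u_j$ be minimizers with data $g_j$, and let $v_j$ be their inverses. We have $E_O[u_j]\le E_O[\Phi_j\circ u]$. By Theorem \ref{ball}, applied on $O$, a subsequence converges weakly, together with its cofactors, to some $\tilde u\in\A_g$. Since $u$ is a minimizer, $E_O[u]\le E_O[\tilde u]$. Hence
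\begin{equation}\label{upper2}
\limsup_{j\to\infty}E_O[u_j]\le E_O[\tilde u]+\frac{\mu_2}{2}\,\e\int_0^1|\dot c|^2 .
\end{equation}

\step{Step 3: Lower bound.} Write $\Psi_{\la_j}(K_{\la_j})=D_j\times[0,\la_j]$ and define
$$
Q_j:=b+\Xi(D_j\times[0,\la_j]),\qquad c_{j,a}(z):=v_j\big(b+\Xi(a,\la_jz)\big).
$$
The sets $Q_j$ have volume $\e\La_j^{-2}$ and shrink to $y_*:=g(c(0))$. By Lemma \ref{inv}, the curves $c_{j,a}$ parametrize $T_j$ as required in (a).

The two end faces of $Q_j$ are the images under $\Phi_j$ of the end faces of $b+\Xi(K_{\la_j})$. The latter shrink to $g(c(0))$ and $g(c(1))$. So for large $j$ the end faces of $Q_j$ lie outside $g_j(\overline\Om)$, where $v_j=g_j^{-1}$. Consequently
\begin{equation}\label{ends}
c_{j,a}(0)\to c(0),\qquad c_{j,a}(1)\to c(1),\qquad\text{uniformly in }a.
\end{equation}
By the chain rule,
\begin{equation}\label{speed}
\dot c_{j,a}(z)=\La_j^{-1}H_j^t(c_{j,a}(z))\,(\nu+o(1)),
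\end{equation}
with a uniform error term. Also $\La_j\int_{T_j}|H_j|\le\sqrt\e\,\|H_j\|_{L^2(O)}$ is bounded. Therefore
\begin{equation}\label{lower}
\int_OH_j:G_j=\frac{\e}{|D_j|}\int_{D_j}\int_0^1e\cdot\dot c_{j,a}\,dz\,da+o(1)\longrightarrow\e\int_0^1e\cdot\dot c .
\end{equation}

\step{Step 4: Matching the bounds.} We have $\|G_j\|_{L^2}^2=\e|e|^2$ and $G_j\rightharpoonup0$. Expanding the squares and using weak convergence, we see that the integral in (c) equals
$$
\frac2{\mu_2}\big(E_O[u_j]-E_O[\tilde u]\big)-2\int_OH_j:G_j+\e|e|^2+o(1).
$$
By \eqref{upper2} and \eqref{lower}, its upper limit is at most $\e\|\dot c-e\|_{L^2}^2<\e\theta^2$. Since $\int_{T_j}|\tilde H|^2\to0$, the upper limit of the mean in (b) is then at most $\|\dot c-e\|^2_{L^2}$. By \eqref{speed}, the same bound holds for the mean of $\|\dot c_{j,a}-e\|^2_{L^2}$ over $D_j$. By \eqref{ends} and Minkowski's inequality, the upper limit of the mean in (a) is at most $[c]^2<\theta^2$. Discarding finitely many $j$, we obtain (a), (b) and (c). \qed

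\section{Failure of Euler-Lagrange Equations}

\begin{theorem}\label{main}
For a typical $g\in\G$, every minimizer $u$ with datum $g$ has the following properties in every ball $B_0\subset\Om$.
\begin{enumerate}
\item[(i)] $|\cof\na u|^2\log(2+|\cof\na u|^2)\notin L^1(B_0)$. In particular $u\notin K^{1,r}(B_0)$ for $r>2$.
\item[(ii)] $u$ is not in equilibrium in $B_0$. That is, if $p$ is any measurable function with $DL(\na u)-p\cof\na u\in L^1(B_0)$, then both \eqref{inner} and \eqref{outer} fail in $B_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{tame}
Let $B_0\subset\Om$ be a ball. There are a segment $Z$, meeting $B_0$ and with endpoints outside $\overline\Om$, and a continuous map $g:\R^3\to\R^3$ with $g|_\Om\in\A$, such that:
\begin{enumerate}
\item[(a)] $g$ is a uniform limit of maps in $\D$, it sends $Z$ to a point, and it is a smooth volume-preserving diffeomorphism of $\R^3\setminus Z$ onto the complement of that point;
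\item[(b)] every minimizer with datum $g$ has properties {\rm(i)} and {\rm(ii)} in $B_0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{id}
If $\Om$ is a ball, then $Z$ meets $\pa\Om$ in two points, and away from them the datum is a smooth embedding.

The identity is the only minimizer for its own boundary values, since the means of $F$ and $H$ depend only on the trace. By Lemma \ref{baire}, the minimizers in Theorem \ref{main} can therefore be taken in any strong neighbourhood of the identity. The same is true in Theorem \ref{tame}, on taking $\delta_0$ small in its proof.
\end{remark}

Both theorems rest on the following lemma. It is important that $\theta_0$ does not depend on $g$, $u$, $\gamma$ or $\e$.

\begin{lemma}\label{blow}
Let $2B\subset\subset\Om$ and let $\sigma$ be a chord through the centre of $B$. There is $\theta_0=\theta_0(B,\sigma,\mu_1,\mu_2)>0$ such that, if $\theta\le\theta_0$ in Theorem \ref{conc}, then $J^B_i(u_j)\to\infty$ for $i=1,2,3$ and for every sequence of minimizers $u_j$ with data $g_j$.
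\end{lemma}

\noindent{\bf Proof.} It suffices to argue along a subsequence satisfying (a)--(c) of Theorem \ref{conc}. Here the positive constants $c_0,c,C$ depend only on $B,\sigma,\mu_1,\mu_2$. Recall that $\La_j^2|T_j|=\e$.

\step{Step 1: The tube crosses $B$.} Let $\varrho$ be the radius of $B$ and let $\theta<\varrho/4$. By (a), at least half of the curves $c_{j,a}$ stay within $2\theta$ of $\sigma$. Each of these spends time at least $\varrho/|e|$ in $B$. Thus
\begin{equation}\label{cross}
|T_j\cap B|\ge c_0|T_j|,\qquad c_0:=\frac{\varrho}{2|e|}.
\end{equation}
By (b), $|H_j|\ge\La_j|e|/2$ on $T_j$, except on a set of measure $C\theta^2|T_j|$. For small $\theta$ it follows that $J_1^B(u_j)\ge c\,\e\log\La_j\to\infty$.

Put $W:=|\tilde F|^2+|\tilde H|^2\in L^1(O)$. By (b), $\int|G_j||H_j-G_j|\le\e\theta|e|$. Together with (c), this gives
\begin{equation}\label{err}
|F_j|^2+|H_j-G_j|\big(|H_j|+|G_j|\big)\le2W+h_j,\qquad\|h_j\|_{L^1}\le C\e\theta .
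\end{equation}

\step{Step 2: The pressure in the tube.} Define a vector field $X_j$ by $X_j(c_{j,a}(z)):=\dot c_{j,a}(z)$ on $T_j$, and $X_j:=0$ elsewhere. The curves end outside $\overline\Om$. So for $\psi\in C_0^\infty(\Om)$,
$$
\int X_j\cdot\na\psi=\frac{|T_j|}{|D_j|}\int_{D_j}\big[\psi(c_{j,a}(1))-\psi(c_{j,a}(0))\big]da=0 .
$$
The tensors $N_j:=\La_j^2\,e\otimes X_j$ are therefore divergence free in $\Om$. By (a) they satisfy $\|N_j-G_j^tG_j\|_{L^1}\le\e\theta|e|$. In particular they are bounded in $L^1$, and Lemma \ref{rep} with $q=0$ shows that $\Pi N_j$ is bounded in $B$, uniformly in $j$.

Choose $M$ with $\int_{\{W>M\}}W\le\e\theta$. By \eqref{err} we can write, in $\Om$,
$$
\Sigma_j=-\mu_2N_j+f_j'+f_j'',\qquad|f'_j|\le CM,\qquad\|f_j''\|_{L^1}\le C\e\theta .
$$
Put $t_j:=\mu_2|e|^2\La_j^2/32$. Applying the first estimate in \eqref{cz} to $f_j'$ and the second to $f_j''$, we get
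$$
|\{x\in B:|\Pi\Sigma_j|>t_j\}|\le C\e\theta\La_j^{-2}+O(\La_j^{-4})=(C\theta+o(1))|T_j| .
$$
By \eqref{err} and Chebyshev's inequality, the set $\{\frac{\mu_1}2|F_j|^2>t_j\}$ obeys the same bound. Hence, for small $\theta$ and large $j$, there is a subset of $T_j\cap B$ of measure at least $c_0|T_j|/2$ on which
$$
|H_j|\ge\La_j|e|/2\qquad\text{and}\qquad p_{u_j}\ge4t_j-t_j-t_j=2t_j .
$$
This gives $J_2^B(u_j)\ge c\,\La_j^3|T_j|=c\,\e\La_j\to\infty$.

\step{Step 3: The force at the point $y_*$.} Take a smooth divergence free field $\xi$, supported in the unit ball, with $\na\xi(0):\nu\otimes\nu=-1$. By rotating one fixed field we may assume $|\xi|+|\na\xi|\le C$. Let $\xi_t(y):=t\,\xi((y-y_*)/t)$. By \eqref{err},
$$
\big|\tau_j+\mu_2|e|^2\La_j^2\,\mathbf 1_{T_j}\,\nu\otimes\nu\big|\le C(W+h_j).
$$
Now $u_j\to y_*$ uniformly on $T_j$, and $u_j\to\tilde u$ in measure. Using \eqref{cross}, we find for fixed $t$
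$$
\liminf_{j\to\infty}\int_\Om\eta\,\tau_j:(\na\xi_t)(u_j)\ge\mu_2|e|^2c_0\e-C\e\theta-C\int_{\{|\tilde u-y_*|\le t\}}W .
$$
The last integral tends to zero with $t$, because $\tilde u$ preserves measure. Since $|\xi_t|\le Ct$, for small $\theta$ we obtain $\liminf J_3^B(u_j)\ge c\,\e/t$ for all small $t$. \qed
\bigskip

\noindent{\bf Proof of Theorem \ref{main}.} Let $2B\subset\subset\Om$ and $k\in\mathbb N$. The set $\{u\in\A:J_i^B(u)>k,\ i=1,2,3\}$ is open. It is also attainable. Indeed, given $g\in\D$, take a minimizer $u$, a chord through the centre of $B$, and a $\theta$-arc with $\theta\le\theta_0$, which exists by Lemma \ref{arcs}. Apply Theorem \ref{conc} with small $\e$. By \eqref{dist} and Lemma \ref{blow}, the datum $g'=g_j$ has the required properties for large $j$.

By Lemma \ref{baire}, for a typical datum every minimizer has $J_1^B=J_2^B=J_3^B=\infty$ for all such balls $B$ with rational centre and radius. This gives (i), and Lemma \ref{crit} gives (ii). \qed
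\bigskip

\noindent{\bf Proof of Theorem \ref{tame}.} Fix a ball $B$ with $2B\subset\subset B_0$, a chord $\sigma$ through its centre in the direction $e_3$, and $\theta\le\theta_0$ smaller than the radius of $B$. Call a map {\it diagonal} if it is affine with gradient $\diag(t^{-1/2},t^{-1/2},t)$ for some $t>0$. We construct $g^k\in\D$, minimizers $u^k$ with data $g^k$, compact sets $Z^k$ and numbers $\delta_k>0$ such that:
\begin{enumerate}
\item $g^k$ is diagonal on $Z^k$, and there is a $\theta$-arc for $(u^k,\sigma)$ in the interior of $g^k(Z^k)$ whose velocity is a constant positive multiple of $e_3$;
\item for $k\ge1$, every minimizer whose datum satisfies \eqref{near}, with $g^k,\delta_k$ in place of $g,\delta$, has $J_i^B>k$ for $i=1,2,3$.
\end{enumerate}
We start with the identity for $g^0$ and $u^0$, the set $Z^0=\overline O$, the arc $\sigma$, and any $\delta_0>0$.

\step{Step 1: The induction.} Apply Theorem \ref{conc} to $u^k$ and the arc in (1), with $U$ the interior of $g^k(Z^k)$. In its proof the chart $\Xi$ can be taken diagonal. Choose minimizers $u_j$ satisfying (a)--(c). For a large $j$ put
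$$
g^{k+1}:=g_j,\qquad u^{k+1}:=u_j,\qquad Z^{k+1}:=g_j^{-1}(Q_j).
$$
Then $Z^{k+1}\subset Z^k$ is a vertical circular cylinder on which $g^{k+1}$ is diagonal. The endpoints $c(0),c(1)$ of its axis are within $\theta$ of those of $\sigma$. Moreover $g^{k+1}=g^k$ outside $Z^k$. Taking first $\e$ small and then $j$ large, we arrange by \eqref{dist} and \eqref{datum} that
\begin{equation}\label{sum}
d(g^{k+1},g^k)\le2^{-k-1}\min_{l\le k}\delta_l,\qquad E_O[g^{k+1}]\le E_O[g^k]+2^{-k},
\end{equation}
and that the radius of $Z^{k+1}$ and the diameter of $Q_j$ are less than $2^{-k}$. For large $j$, Lemmas \ref{blow} and \ref{baire} provide $\delta_{k+1}$ with property (2).

It remains to find the next arc. By (a), $[c_{j,a}]<\theta$ for a set of $a$ of positive measure. For each such $a$, the curves
$$
z\mapsto c_{j,a}\big(t+(1-3s)z\big),\qquad s<t<2s,
$$
converge to $c_{j,a}$ in $W^{1,2}$ as $s\to0$, uniformly in $t$. So for some rational $s>0$ they all satisfy $[\,\cdot\,]<\theta$, for a set of $a$ of positive measure. These curves are the images under $v_j$ of a three-parameter family of translates of one vertical segment, lying in the interior of $Q_j=g^{k+1}(Z^{k+1})$. This proves (1) for $k+1$.

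\step{Step 2: The limit.} The cylinders $Z^k$ decrease to a segment $Z$ which meets $B$ and has its endpoints outside $\overline\Om$. The sets $g^k(Z^k)$ decrease to a point. For $l\ge k$ we have $g^l=g^k$ outside $Z^k$, and hence $g^l(Z^k)=g^k(Z^k)$. Thus $g^k$ converges uniformly to a map $g$ satisfying (a). By \eqref{sum} and Theorem \ref{ball}, $g|_\Om\in\A$. By \eqref{sum} and the lower semicontinuity of $m$,
$$
\|g-g^k\|_{L^2(\pa\Om)}\le\delta_k,\qquad m(g)\le m(g^k)+\delta_k\qquad\text{for all }k.
$$
By (2), every minimizer with datum $g$ has $J_1^B=J_2^B=J_3^B=\infty$. Now (b) follows from Lemma \ref{crit}. \qed

\section{Failure of Partial Regularity}

\begin{theorem}\label{disc}
For a typical $g\in\G$, every minimizer $u$ with datum $g$ is one-to-one almost everywhere, takes values in $\overline O$, and satisfies
$$
\operatorname*{ess\,osc}_{B}u=\operatorname{diam}O\qquad\text{for every ball }B\subset\Om .
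$$
In particular, no representative of $u$ is continuous at any point of $\Om$.
\end{theorem}

\noindent{\bf Proof.} The first two assertions are in Lemma \ref{inv}. Let $B\subset\Om$ be a ball and let $V$ be an open ball meeting $\pa O$. The set
$$
\mathcal O(B,V):=\{u\in\A:\ |B\cap u^{-1}(V)|>0\}
$$
is open. We claim that it is attainable. Given $g\in\D$, choose a chord through the centre of $B$ which starts at a point $x_0\in V$ near which $g$ is the identity. Apply Lemma \ref{arcs} and Theorem \ref{conc} with small $\theta$ and $\e$. Then $y_*\in V$, so $u_j(T_j)\subset V$ for large $j$. Also $|T_j\cap B|>0$, as in \eqref{cross}. The minimizers $u_j$ were arbitrary, so for large $j$ all minimizers with datum $g_j$ lie in $\mathcal O(B,V)$. This proves the claim.

Apply Lemma \ref{baire} to all rational $B$ and $V$. For a typical datum, the essential range of every minimizer on every ball then contains $\pa O$. \qed

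\begin{remark}\label{noeps}
Finitely many of the conditions $\mathcal O(B,V)$ hold on a dense open subset of $\G$, and hence for smooth data near the identity. Thus for every $\delta>0$ there is $g\in\D$ whose minimizers all satisfy $\|F-Id\|_{L^2}+\|H-Id\|_{L^2}<\delta$, and yet oscillate by at least $\operatorname{diam}O-\delta$ on every ball of radius $\delta$ in $\Om$. So there is no interior small-excess estimate of the kind proved in \cite{Ev}, even among minimizers with smooth diffeomorphic data.
\end{remark}

\begin{remark}
If one allows an unbounded datum and asks only for the failure of $C^1$ regularity, there is a short argument which does not involve the energy. Let $\{a_k\}$ be dense in $\R^2$ and put
$$
\psi(x'):=\sum_k2^{-k}\log^+\log^+\frac1{|x'-a_k|}\in W^{1,2}(\R^2),\qquad g(x):=(x',x_3+\psi(x')).
$$
Then $g\in\A$. If $|x_3|\le R$ on $\Om$, then $g$ takes its values in $N:=\{y:\psi(y')\le y_3+R\}$. This set is closed, since $\psi$ is lower semicontinuous. It is nowhere dense, since it misses the lines $y'=a_k$. By Lemma \ref{inv}(a), every $w\in K^{1,2}$ with trace $g$ and $\det\na w>0$ a.e. takes almost all its values in $N$. By the inverse function theorem, $w$ is not $C^1$ on any open set. Hence partial regularity fails for every energy having a minimizer in such a class. This includes the compressible energies $L(P)+h(\det P)$ covered by \cite{B77}, where $h(t)=+\infty$ for $t\le0$.
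\end{remark}

\section{Spurious pressures}

\begin{theorem}\label{spur}
For a typical $g\in\G$, every minimizer $u$ with datum $g$ has the following property. For each $f\in L^1(\Om,\R^3)$ there is $p\in L^1(\Om)$ such that $p\cof\na u\in L^1(\Om)$ and
$$
\div\,[DL(\na u)-p\cof\na u]=f\quad\text{in }\Om,
$$
in the sense of distributions.
\end{theorem}

\noindent{\bf Proof.} Let $\mathrm{Lip}_0$ be the space of Lipschitz maps $\phi:\R^3\to\R^3$ vanishing outside $\Om$.

\step{Step 1: A tube carries a pair of point forces.} Fix distinct $x_1,x_2\in\Om$, an index $i$, and $\delta>0$. Let $\mathcal O$ be the set of $u\in\A$ for which some $p\in L^\infty(\Om)$ satisfies
$$
\int_\Om|p||H|<|x_2-x_1|+\delta,\qquad
\sup_{\substack{\phi\in\mathrm{Lip}_0\\|\na\phi|\le1}}\Big|\int_\Om pH:\na\phi-\phi^i(x_2)+\phi^i(x_1)\Big|<\delta .
$$
This set is open, and we claim that it is attainable. Take a chord with $\sigma(z_1)=x_1$ and $\sigma(z_2)=x_2$, where $z_1<z_2$. Apply Lemma \ref{arcs} and Theorem \ref{conc} with $\nu=e_i$, $4\theta<\delta$ and $\e$ small. Let $T_j'$ be the part of $T_j$ where $z_1<z<z_2$, and put $p_j:=(\La_j|T_j|)^{-1}\mathbf 1_{T'_j}$. By (b), $\int p_j|H_j|\le|x_2-x_1|+\theta$.

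Let $X_j$ be as in the proof of Lemma \ref{blow}. By (a) and (b), the mean of $|\La_j^{-1}H_j-e_i\otimes X_j|$ over $T_j$ is less than $2\theta$. For smooth $\phi$ on $\R^3$ with $|\na\phi|\le1$,
$$
\frac1{|T_j|}\int_{T_j'}X_j\cdot\na\phi^i=\frac1{|D_j|}\int_{D_j}\big[\phi^i(c_{j,a}(z_2))-\phi^i(c_{j,a}(z_1))\big]da ,
$$
and by (a) this is within $2\theta$ of $\phi^i(x_2)-\phi^i(x_1)$. Hence
$$
\Big|\int_{\R^3}p_jH_j:\na\phi-\phi^i(x_2)+\phi^i(x_1)\Big|\le4\theta .
$$
By mollification this extends to $\phi\in\mathrm{Lip}_0$ with $|\na\phi|\le1$, for which the integrand vanishes a.e. outside $\Om$. So $u_j\in\mathcal O$. As the minimizers were arbitrary, the claim follows.

\step{Step 2: Duality.} By Lemma \ref{baire}, for a typical datum every minimizer lies in all of these sets with $x_1,x_2,\delta$ rational. Letting $\delta\to0$, we obtain
\begin{equation}\label{below}
\|\na\phi\|_{L^\infty}\le\sqrt3\,\Big\|\frac{H}{|H|}:\na\phi\Big\|_{L^\infty(\Om)}\qquad\text{for all }\phi\in\mathrm{Lip}_0 .
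\end{equation}
Let $\mathcal N$ be the closed subspace of divergence free tensors in $L^1(\Om,\M)$. Consider the operator
$$
L^1(\Om)\to L^1(\Om,\M)/\mathcal N,\qquad r\mapsto rH/|H|+\mathcal N .
$$
The dual of the quotient is the weak$^*$ closure in $L^\infty$ of the gradients of maps in $C_0^\infty(\Om,\R^3)$. This closure consists of gradients of maps in $\mathrm{Lip}_0$. So \eqref{below} says that the adjoint operator is bounded below. By the closed range theorem, the operator is onto.

Write $f=\div A$ with $A=\na(\Gamma*f)\in L^1(\Om,\M)$. Since $DL(\na u)-A\in L^1$, there is $r\in L^1(\Om)$ with $DL(\na u)-A-rH/|H|\in\mathcal N$. The function $p:=r/|H|$ has the required properties. \qed

\end{document}
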